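# The optimal rate in Colding's sphere stability theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be a closed manifold with $\mathrm{Ric}\ge n-1$ and volume $(1-\delta)\operatorname{vol}S^n$. We prove that $d_{GH}(M,S^n)\le C(n)\,\delta$. Moreover, the volume deficit, the Gromov–Hausdorff distance to the sphere, the radius deficit, and the deficits of the $n$-th and $(n+1)$-st eigenvalues are all comparable up to dimensional constants. This is the optimal quantitative form of the sphere theorems of Colding, Petersen and Aubry.

## 1. Introduction

Throughout, $M$ is a complete connected Riemannian manifold of dimension $n\ge2$ with $\mathrm{Ric}\ge n-1$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$, and set
$$\delta=1-\frac{\operatorname{vol}M}{\operatorname{vol}S^n},\qquad \operatorname{rad}M=\min_x\max_y d(x,y).$$
By the theorems of Bishop, Myers and Lichnerowicz, $\delta\ge0$, $\operatorname{rad}M\le\operatorname{diam}M\le\pi$ and $\lambda_1\ge n$.

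### Previous results

Colding [C1, C2] proved that if one of $\delta$, $d_{GH}(M,S^n)$ and $\pi-\operatorname{rad}M$ is small, then so are the others. Petersen [P] added $\lambda_{n+1}-n$ to this list. Aubry [A] added $\lambda_n-n$ and showed that $\lambda_{n-1}-n$ cannot be added.

The best rates I know of are also due to Aubry. He proved
$$d_{GH}(M,S^n)\le C\delta^{\beta(n)},\qquad d_{GH}(M,S^n)\le C(\lambda_n-n)^{\beta(n)}$$
for some $\beta(n)>0$. The explicit estimates behind these are
$$d_{GH}(M,S^n)\le C(\lambda_{n+1}-n)^{\frac1{384(n+1)^3}},\qquad \delta\le C(\lambda_{n+1}-n)^{\frac1{2(n+1)}}.$$
Aubry's exponent is still the one used in recent work [KP]. Wang and Zhao [WZ] showed that the eigenfunction map used in [P, A] is a bi-Hölder diffeomorphism.

### New results

**Theorem 1.** *There is a constant $C(n)$ such that each of the five numbers*
$$\delta,\qquad d_{GH}(M,S^n),\qquad \pi-\operatorname{rad}M,\qquad 1-\frac n{\lambda_n},\qquad 1-\frac n{\lambda_{n+1}}$$
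*is at most $C(n)$ times any other.*

Thus every exponent above can be replaced by $1$. This is best possible, since all five numbers have order $t$ on the round sphere of radius $1-t$. The main step is the following.

**Theorem 2.** *If $\delta\le\delta_0(n)$, there is a surjective, $(1+C\delta)$-Lipschitz, $C^1$ map $\Phi:M\to S^n$ with*
$$\sup_{x,y\in M}\big|d(x,y)-d_{S^n}(\Phi x,\Phi y)\big|\le C\delta,\qquad \|\Phi_\#\operatorname{vol}_M-\operatorname{vol}_{S^n}\|_{TV}\le C\delta,$$
*where $C=C(n)$. The map is equivariant for a homomorphism $\operatorname{Isom}(M)\to O(n+1)$.*

By equivariance, $d_{GH}(M/\Gamma,S^n/\Gamma)\le C(n)\delta$ for every closed group $\Gamma$ of isometries. This gives the linear rate in Aubry's stability theorem for spherical space forms as well. Theorem 1 also improves the exponent in the almost rigidity theorem of [KP] to $1$.

### Method

Our first step resembles the approach of Cavalletti, Maggi and Mondino [CMM], who proved a quantitative Lévy–Gromov inequality. They decompose the space into transport rays and control the average one-dimensional deficit by the global deficit. Most rays are then long and close to the model, and the remaining task is to control how the rays fit together.

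We decompose the volume deficit in polar coordinates, using the transport rays of all the functions $d(x,\cdot)$ at once. Averaging over these decompositions gives an estimate that is linear in $\delta$ and holds on every ball (Lemma 3). From it we build a map whose differential is isometric up to $O(\delta)$, on average over balls somewhat larger than its own distortion (Proposition 6). Moving mass along a tube of width $\sqrt\delta$ then bounds the distortion by $C\delta$ plus a small multiple of itself.

Some ideas are borrowed. Colding introduced the use of $\cos d(x,\cdot)$ as an approximate eigenfunction. Embedding a space in $L^2$ by distance functions is a standard device of Gromov, Fukaya and Yamaguchi. The use of Ruh's bundle $\mathbb R\oplus TM$, the eigenvalue count in §4 and the degree computation in §7 follow [A].

## 2. Conventions and standard facts

Constants $c,C>0$, and those in $O(\cdot)$, depend only on $n$. If $\delta=0$ then $M=S^n$. So until the end of §8 we assume $0<\delta\le\delta_0$, where $\delta_0(n)\le\frac14$ is decreased finitely many times. Put
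$$N=n+1,\qquad \Lambda=\log(1/\delta),\qquad m=\operatorname{vol}_M/\operatorname{vol}S^n,$$
so that $m(M)=1-\delta$. Norms and unmarked integrals refer to $m$, and $\operatorname{av}u=m(M)^{-1}\int u$. Let $\varphi_i$ be orthonormal eigenfunctions for the $\lambda_i$.

By Bishop–Gromov, $cr^n\le m(B_r)\le Cr^n$ for $r\le\pi$. Bishop's inequality on the universal cover shows that $M$ is simply connected, hence orientable.

The kernel $H_t$ of the heat semigroup $P_t$ satisfies the Li–Yau bounds [LY]
$$H_t(x,y)+\sqrt t\,|\nabla_xH_t(x,y)|\le Ct^{-n/2}e^{-d(x,y)^2/(Ct)},\qquad 0<t\le1.\tag{2.1}$$

For Lipschitz $u$ and a finite signed measure $\nu$, the equation $\Delta u=\nu$ means that $\int\psi\,d\nu=-\int\langle\nabla\psi,\nabla u\rangle$ for all Lipschitz $\psi$. We identify a function $f$ with the measure $fm$. Differentiating $P_\varepsilon u=P_1u-\int_\varepsilon^1P_t\Delta u\,dt$, using (2.1) and letting $\varepsilon\to0$ gives
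$$|\nabla u|(x)\le C\int d(x,y)^{1-n}\,d\big(|\Delta u|+|u|m\big)(y)\quad\text{for a.e. }x.\tag{2.2}$$

Suppose that $\nu\ge0$ and $\nu(B_r)\le a\,r^{n-1}$ for all balls. Summing over dyadic annuli gives
$$\int d(x,y)^{\frac32-n}d\nu(y)\le Ca,\qquad \int_{B_r}\!\int d(x,y)^{1-n}d\nu(y)\,dm(x)\le Ca\,r^n\log\big(2+\tfrac1r\big).\tag{2.3}$$

Finally, let $E_x=\mathbb R\oplus T_xM$, a Euclidean space of dimension $N$, and write $Ju=(u,\nabla u)$.

## 3. The deficit along transport rays

The function $d(x,\cdot)$ is a Kantorovich potential for transporting $m$ to the point $x$. Its transport rays are the minimizing geodesics from $x$, and the corresponding disintegration is
$$\int\psi\,dm=\int_{S_xM}\int_0^\pi\psi(\exp_xtv)\,j_{x,v}(t)\,\omega(t)\,dt\,dv .$$
Here $dv$ is the uniform probability measure, and $\omega$ is the probability density on $[0,\pi]$ proportional to $\sin^{n-1}$. By Bishop's comparison, $j_{x,v}$ is nonincreasing with values in $[0,1]$. It vanishes after the cut time. For every $x$, the volume deficit is the average of the deficits of the rays:
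$$\delta=\int_{S_xM}\int_0^\pi\big(1-j_{x,v}(t)\big)\,\omega(t)\,dt\,dv.\tag{3.1}$$

Define
$$k_p(x)=k_x(p)=\cos d(x,p),\qquad \kappa(x)=\int k_x,\qquad L_x(p)=Jk_p(x)\in E_x.$$
If $p=\exp_xtv$ with $t$ less than the cut time, then $L_x(p)=(\cos t,\ \sin t\;v)$. The cut locus is closed and null. So for bounded $f$, dominated convergence shows that $x\mapsto\int k_xf$ is $C^1$, and $J$ of this function equals $\int L_xf$.

**Lemma 3.**

(a) *For every $x$ and every unit $\xi\in E_x$,*
$$\frac1N-\delta\le\int\langle L_x,\xi\rangle^2\le\frac1N,\qquad |J\kappa(x)|\le\delta.$$

(b) *The distribution $\mu_p=(\Delta+n)k_p$ is a nonnegative measure of mass $n\kappa(p)\le n\delta$. The measure $\mu=\int\mu_p\,dm(p)$ satisfies $\mu(B_r)\le C\delta r^{n-1}$ for every ball.*

(c) *For all $x,y$, we have $\|k_x-k_y\|_1\ge c\,d(x,y)$.*

*Proof.* (a) By (3.1), $(L_x)_\#m$ is the uniform probability measure on the unit sphere of $E_x$ minus a nonnegative measure of mass $\delta$. The uniform measure has mean $0$ and covariance $I/N$. Both claims follow.

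(b) Let $\psi\ge0$ be Lipschitz. On a ray from $p$, the integrand $-\langle\nabla\psi,\nabla k_p\rangle+n\psi k_p$ equals $\psi'\sin t+n\psi\cos t$. The ray therefore contributes a fixed positive multiple of
$$\int_0^\pi(\psi\sin^nt)'\,j_{p,v}\,dt=\int\psi\sin^nt\;d(-j_{p,v})\ge0.$$
So $\mu_p$ is a nonnegative measure, and $\psi=1$ gives its mass.

By the symmetry of $k$, we have $\mu=(\Delta+n)\kappa$. Part (a) then gives
$$\int\psi\,d\mu\le\delta\int\big(|\nabla\psi|+n\psi\big).$$
Take $\psi$ to be a cutoff between $B_r$ and $B_{2r}$.

(c) Let $r=d(x,y)>0$. If $r\ge\frac12$, integrate over $B_{1/8}(x)$.

Otherwise, let $\Sigma\subset S_xM$ be the set of $v$ with $\exp_xtv\in B_{r/4}(y)$ for some $t\in[\frac{3r}4,\frac{5r}4]$. Then $cr^n\le m(B_{r/4}(y))\le Cr^n|\Sigma|$, so $|\Sigma|\ge c$.

By (3.1), the points $p=\exp_xsv$ with $v\in\Sigma$, $1\le s\le2$ and $d(x,p)=s$ have measure at least $c-\delta$. For such $p$ we have $d(y,p)\le s-r/2$, and hence $k_y(p)-k_x(p)\ge cr$. ∎

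## 4. Low eigenfunctions

**Lemma 4.** *Let $0\le\tau\le1$. Let $f$ be a linear combination of eigenfunctions with eigenvalues in $[n,n+\tau]$, normalized by $\operatorname{av}f^2=1/N$. Then*
$$|Jf|^2\le1+C\tau\ \text{ on }M,\qquad \int|\nabla^2f+fg|^2\le C\tau.$$

*Proof.* Any $\psi$ in this span equals $P_1\tilde\psi$ with $\|\tilde\psi\|_2\le C\|\psi\|_2$. So $\|J\psi\|_\infty\le C\|\psi\|_2$ by (2.1). Hence $|Jf|\le C$, and $b=\Delta f+nf$ satisfies $|Jb|\le C\tau$.

For $u=|Jf|^2$, Bochner's formula gives
$$\tfrac12\Delta u\ge|\nabla^2f+fg|^2+\langle\nabla f,\nabla b\rangle-fb\ge|\nabla^2f+fg|^2-C\tau.$$
Integrating proves the second claim. The same inequality gives $u\le P_1u+C\tau$ and, since $\int\Delta u=0$, also $\|\Delta u\|_1\le C\tau$. Therefore
$$|P_1u-\operatorname{av}u|=\Big|\sum_{i\ge1}\frac{e^{-\lambda_i}}{\lambda_i}\varphi_i\int\varphi_i\Delta u\Big|\le\sup_xH_1(x,x)\,\|\Delta u\|_1\le C\tau.$$
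Since $\operatorname{av}u\le1+\tau$, the first claim follows. ∎

Put $G_i=(m(M)/N)^{1/2}\varphi_i$, so that $\operatorname{av}|JG_i|^2=(1+\lambda_i)/N\ge1$ for $i\ge1$. Suppose $\lambda_l\le n+\tau$. The linear map
$$Q_x:\mathbb R^l\to E_x,\qquad Q_xa=\sum_{i=1}^la_i\,JG_i(x),$$
has rank at most $N$, and its squared operator norm is at most $1+C\tau$. Thus
$$l\le\operatorname{av}|Q_x|_{HS}^2\le N(1+C\tau).$$

We may therefore fix $\tau_0=\tau_0(n)\in(0,1]$ such that the number $l$ of eigenvalues in $[n,n+\tau_0]$ is at most $N$. Let $\Pi$ be the orthogonal projection onto the span of $\varphi_1,\dots,\varphi_l$. These functions are bounded by $C$, so $\Pi$ has norm at most $C$ on $L^\infty$.

**Lemma 5.** *If $u$ is Lipschitz and $\nu=(\Delta+n)u$ is a measure, then*
$$|(I-\Pi)u|(x)\le C\int d(x,y)^{\frac32-n}\,d|\nu|(y)\quad\text{for a.e. }x.$$

*Proof.* Define
$$R(x,y)=\int_0^1e^{nt}H_t(x,y)\,dt+\sum_{i\ge0}c_i\varphi_i(x)\varphi_i(y).$$
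Here $c_i=-\int_0^1e^{(n-\lambda_i)t}dt$ for $1\le i\le l$, and $c_i=e^{n-\lambda_i}/(\lambda_i-n)$ for all other $i$.

The operator with kernel $R$ annihilates $\varphi_1,\dots,\varphi_l$ and multiplies every other $\varphi_i$ by $1/(\lambda_i-n)$. Hence $(I-\Pi)u=-\int R(\cdot,y)\,d\nu(y)$. Since $|c_i|\le Ce^{-\lambda_i}$, (2.1) gives $|R|\le Cd^{\frac32-n}$. ∎

## 5. The map

Define the $C^1$ map $F:M\to\mathbb R^l$ by
$$F_i(x)=\sqrt N\int\cos d(x,p)\,\varphi_i(p)\,dm(p).$$
Part (i) below allows us to define $\Phi=F/|F|:M\to S^n$ and its distortion
$$D=\max_{x,y}\big|d(x,y)-d_{S^n}(\Phi x,\Phi y)\big|.$$

**Proposition 6.**

(i) *$l=N$, and $1-C\delta\le|F|\le1$.*

(ii) *$\big(\langle\nabla F_i,\nabla F_j\rangle\big)_{ij}=I-FF^T-S$, where $S\ge0$ and $\sigma=\operatorname{tr}S$ takes values in $[\delta,N]$.*

(iii) *$|(\Delta+n)F|\le C\mu$ and $\|(I-\Pi)F\|_\infty\le C\delta$.*

(iv) *$d(x,y)\le C\big(|F(x)-F(y)|+\delta\big)$ for all $x,y$.*

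(v) *On every ball of radius $r\ge\delta$,*
$$\int_{B_r}\sigma\le C\delta r^n\Big(1+\Lambda\min\Big\{1,\frac{D+\delta}r\Big\}\Big).$$

*Proof.* We study the remainder
$$w_p(x)=\big((I-\Pi)k_x\big)(p)=k_p(x)-N^{-1/2}\sum_{i=1}^l\varphi_i(p)F_i(x).$$
It satisfies $|Jw_p|\le C$. Put $W=\sup_{p,x}|w_p(x)|$.

*Step 1: the differential.* Let $A_xa=\sum a_iJF_i(x)=\sqrt N\int L_x\sum a_i\varphi_i$. By Lemma 3(a) and Cauchy–Schwarz, $\|A_x\|\le1$. So $S=I-A_x^TA_x\ge0$.

For now define $\sigma=N-|A_x|^2_{HS}$. This equals $\operatorname{tr}S$ once we know that $l=N$. We have $Jw_p(x)=((I-\Pi)L_x)(p)$ and $|L_x|=1$. Pythagoras' theorem in $L^2(m)$ therefore gives
$$\sigma(x)=N\delta+N\int|Jw_p(x)|^2\,dm(p).\tag{5.1}$$

*Step 2: linear bounds.* We have $(\Delta+n)F_i=\sqrt N\int\varphi_i(p)\,\mu_p\,dm(p)$, which proves the first part of (iii). The second part follows from Lemma 5, Lemma 3(b) and (2.3).

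Lemma 5 applied to $k_x$, together with $\mu_x(M)\le n\delta$, gives
$$\int|w_p(x)|\,dm(p)\le C\delta\quad\text{for every }x.\tag{5.2}$$
By this and Lemma 3(a),
$$|F(x)|^2=N\|k_x\|_2^2-N\int w_p(x)^2\,dm(p)\in[1-C\delta,\,1].$$
Also, Lemma 3(c) and (5.2) give
$$c\,d(x,y)\le\|\Pi(k_x-k_y)\|_2+C\delta=N^{-1/2}|F(x)-F(y)|+C\delta,$$
which is (iv).

*Step 3: the energy of the remainder.* We have
$$|\Delta w_p|+|w_p|m\le\nu_p:=\mu_p+C\mu+N|w_p|m.$$
By Lemma 3(b) and (5.2), the measure $\nu=\int\nu_p\,dm(p)$ satisfies $\nu(B_r)\le C\delta r^{n-1}$ for all balls. For $r\ge\delta$, (2.2) and (2.3) give
$$\int\!\!\int_{B_{2r}}|\nabla w_p|\,dm\,dm(p)\le C\delta\Lambda r^n.\tag{5.3}$$

Since $|\nabla w_p|\le C$, the same bound holds for $|\nabla w_p|^2$. For a second bound, test $\Delta w_p$ against $w_p$ times a cutoff between $B_r$ and $B_{2r}$:
$$\int_{B_r}|\nabla w_p|^2\le W\Big(\nu_p(B_{2r})+\frac1r\int_{B_{2r}}|\nabla w_p|\Big).$$
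By (5.3), the integral of the right side over $p$ is at most $CW\delta\Lambda r^{n-1}$. Inserting the two bounds and (5.2) into (5.1), we get
$$\int_{B_r}\sigma\le C\delta r^n\big(1+\Lambda\min\{1,W/r\}\big).\tag{5.4}$$

In particular $\int_M\sigma\le C\delta\Lambda$. Since $\sigma\ge N-l$ everywhere, $l=N$ when $\delta_0$ is small. This completes (i) and (ii).

*Step 4: comparing $W$ with $D$.* By (i) and the definition of $D$,
$$k_x(p)=F(x)\cdot F(p)+O(D+\delta).$$
Apply $I-\Pi$ in the variable $p$ and use (iii). This gives $W\le C(D+\delta)$, so (5.4) implies (v). ∎

By (ii), $F$ is $1$-Lipschitz. By (i), $\Phi$ is then $(1+C\delta)$-Lipschitz, so
$$d_{S^n}(\Phi x,\Phi y)\le d(x,y)+C\delta.\tag{5.5}$$

## 6. The distortion is linear

**Proposition 7.** $D\le C\delta$.

*Proof.* Fix $x,y\in M$. Put $\ell=d_{S^n}(\Phi x,\Phi y)\in[0,\pi]$ and $\theta=\sqrt\delta$. Proposition 6 is invariant under rotations of $\mathbb R^N=\mathbb C\times\mathbb R^{n-1}$, so we may assume $\Phi x=(1,0)$ and $\Phi y=(e^{i\ell},0)$.

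*Step 1: coordinates on a thin tube.* For $z=(Re^{it},\xi)$ with $R>\frac12$ and $-\frac\pi2<t<\frac{3\pi}2$, put $\Psi(z)=(t,\xi)\in\mathbb R^n$. Let $U=\Psi\circ F$ on the open set $\Omega\subset M$ where it is defined. With $\mathbf e=(1,0,\dots,0)$, we have $U(x)=0$ and $U(y)=\ell\mathbf e$.

For $0\le s\le\ell$ set
$$\rho=\rho(s)=\delta+\theta\min\{s,\ell-s\},\qquad \Omega_s=\{q\in\Omega:|U(q)-s\mathbf e|\le\rho\}.$$
Then $\delta\le\rho\le2\theta$. On $\Omega_s$ we have $|\xi|\le2\theta$ and $R=1+O(\delta)$, so $\Omega_s$ is a compact subset of $\Omega$. The set $F(\Omega_s)$ has diameter at most $C\rho$. By Proposition 6(iv), $\Omega_s$ therefore lies in a ball of radius $C\rho$.

We claim that on $\Omega_s$
$$\big(\langle\nabla U_i,\nabla U_j\rangle\big)_{ij}=I+O(\sigma),\qquad |\Delta U|\le C\big(\mu+(\sigma+\theta)m\big).\tag{6.1}$$
The first estimate follows from Proposition 6(ii), the bound $\sigma\ge\delta$, and
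$$d\Psi\,(I-zz^T)\,d\Psi^T=\operatorname{diag}(R^{-2},\,I-\xi\xi^T)=I+O(\delta).$$

For $U_2,\dots,U_n$, the second estimate follows from Proposition 6(iii) and $|\xi|\le2\theta$. For $U_1$, the chain rule gives
$$\Delta U_1=\nabla t(F)\cdot\Delta F+\operatorname{tr}\big(\nabla^2t(F)\,(I-FF^T-S)\big).$$
The function $t(z)$ is harmonic and homogeneous of degree zero. So $\nabla t\cdot z$, $\operatorname{tr}\nabla^2t$ and $\nabla^2t(z,z)$ all vanish, and $|\Delta U_1|\le C(\mu+\sigma m)$. This proves (6.1).

*Step 2: the function $h=d(x,\cdot)-U_1$ is small on the tube.* We use the elementary inequality
$$|\mathbf e+\zeta|\le1+\zeta_1+\delta/2\qquad\text{for }|\zeta|\le\theta.\tag{6.2}$$
Let $q\in\Omega_s$ and $u=U(q)=(t,\xi)$. Then $u$ is within $\delta$ of a point $s(\mathbf e+\zeta)$, and $\ell\mathbf e-u$ is within $\delta$ of a point $(\ell-s)(\mathbf e+\zeta')$, with $|\zeta|,|\zeta'|\le\theta$. By (6.2),
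$$|u|\le t+C\delta,\qquad |\ell\mathbf e-u|\le\ell-t+C\delta.$$

The point $\Phi q$ has longitude $t$ and latitude $\beta=\arcsin(|\xi|/|F(q)|)\le|\xi|+C\delta$. The spherical metric $\cos^2\!\beta\,dt^2+d\beta^2$ is at most $dt^2+d\beta^2$. Hence
$$d_{S^n}(\Phi x,\Phi q)\le t+C\delta,\qquad d_{S^n}(\Phi q,\Phi y)\le\ell-t+C\delta.$$
These two distances add up to at least $\ell$, so the first equals $t+O(\delta)$. Thus
$$|h|\le D+C\delta\quad\text{on }\Omega_s.\tag{6.3}$$

*Step 3: moving a bump along the tube.* Fix a smooth $\chi\ge0$ with compact support in the open unit ball of $\mathbb R^n$, equal to $1$ on the ball of radius $\frac12$. Define
$$\chi_s(u)=\rho^{-n}\chi\Big(\frac{u-s\mathbf e}\rho\Big),\qquad v(u)=\mathbf e+\rho'\,\frac{u-s\mathbf e}\rho,\qquad a=\chi_sv.$$
For $s\ne\ell/2$, direct differentiation gives
$$\partial_s\chi_s=-\operatorname{div}a,\qquad |a|\le C\rho^{-n},\qquad |\nabla a|\le C\rho^{-n-1}.$$

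Let $Z(s)=\int_\Omega h\,\chi_s(U)$, which is Lipschitz in $s$, and let $X=\sum_ia_i(U)\nabla U_i$. Test $\Delta U_i$ against $h\,a_i(U)$ and sum over $i$:
$$-\int h\sum_{i,j}(\partial_ja_i)(U)\langle\nabla U_j,\nabla U_i\rangle=\int\langle\nabla h,X\rangle+\sum_i\int h\,a_i(U)\,d(\Delta U_i).$$
We have $Z'(s)=-\int h\,(\operatorname{div}a)(U)$. So (6.1) and (6.3) yield
$$Z'(s)\le\int\langle\nabla h,X\rangle+C(D+\delta)\Big(\rho^{-n-1}\!\int_{\Omega_s}\!\sigma+\rho^{-n}\mu(\Omega_s)+\theta\Big).$$

Since $d(x,\cdot)$ is $1$-Lipschitz, (6.1), (6.2) and $\sigma\ge\delta$ give
$$\langle\nabla h,X\rangle\le|X|-\langle\nabla U_1,X\rangle\le\chi_s(U)\big(|v|-v_1+C\sigma\big)\le C\chi_s(U)\,\sigma.$$

We now apply Proposition 6(v) on a ball of radius $C\rho$ containing $\Omega_s$. For $\int\langle\nabla h,X\rangle$ we use the second entry of the minimum, and for the other term we use the first. Together with Lemma 3(b), this gives
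$$Z'(s)\le C\delta+C(D+\delta)\Big(\frac{\delta\Lambda}{\rho(s)}+\theta\Big).$$
Since $\int_0^\ell ds/\rho(s)\le C\Lambda/\theta$, it follows that
$$Z(\ell)-Z(0)\le C\delta+C\sqrt\delta\,\Lambda^2(D+\delta).\tag{6.4}$$

*Step 4: the endpoints.* We have $\Omega_0\subset B_{C\delta}(x)$ and $\Omega_\ell\subset B_{C\delta}(y)$. So $h=O(\delta)$ on $\Omega_0$, and $h=d(x,y)-\ell+O(\delta)$ on $\Omega_\ell$.

Both $\int\chi_0(U)$ and $\int\chi_\ell(U)$ are at most $C$. The second is at least $c$, because $\chi_\ell(U)=\delta^{-n}$ on $B_{c\delta}(y)$. Therefore (6.4) gives
$$d(x,y)-\ell\le C\delta+C\sqrt\delta\,\Lambda^2D.$$

Take the maximum over $x,y$ and combine with (5.5) to get $D\le C\delta+C\sqrt\delta\,\Lambda^2D$. For $\delta_0$ small, the last term is at most $D/2$. ∎

## 7. Eigenvalues, degree, and the proof of Theorem 2

**Lemma 8.** $\lambda_{n+1}-n\le C\max\kappa\le C\delta$.

*Proof.* Testing $(\Delta+n)k_x=\mu_x$ against $\varphi_N$ gives
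$$(\lambda_N-n)\,|F_N(x)|=\sqrt N\,\Big|\int\varphi_N\,d\mu_x\Big|\le C\kappa(x).$$
It remains to show that $\max|F_N|\ge c$. By Proposition 6(ii) and (v), $\int|JF_N|^2\ge\int(1-\sigma)\ge\frac12$. By Proposition 6(iii) and integration by parts, $\int|JF_N|^2=N\int F_N^2+O(\delta)$. So $\int F_N^2\ge c$. ∎

**Lemma 9.** *The map $G=(G_1,\dots,G_N)$ satisfies $|G|\ge1-C\delta^{1/N}$, and $G/|G|:M\to S^n$ has nonzero degree.*

*Proof.* By Lemma 8, we may apply Lemma 4 with $\tau=C\delta$. Thus $\|Q_x\|^2\le1+C\delta$, and in particular $|G|^2\le1+C\delta$.

Since $\operatorname{av}|G|^2=1$, the function $1+C\delta-|G|^2$ is nonnegative, $C$-Lipschitz and has integral $O(\delta)$. The lower volume bound for balls shows that it is at most $C\delta^{1/N}$ everywhere.

Let $\Theta(x)=\det Q_x$. The squared singular values of $Q_x$ are at most $1+C\delta$, and their sum has average at least $N$. Hence $\operatorname{av}\big||\Theta|-1\big|\le C\delta$.

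The connection
$$\nabla^E_V(b,Y)=\big(Vb-\langle Y,V\rangle,\ \nabla_VY+bV\big)$$
on $\mathbb R\oplus TM$ is metric, and $\nabla^E_VJf=(0,\nabla_V\nabla f+fV)$. So $|\nabla\Theta|\le C\sum_i|\nabla^2G_i+G_ig|$. Lemma 4 and the Poincaré inequality give $\|\Theta-\operatorname{av}\Theta\|_2\le C\sqrt\delta$, and therefore $|\operatorname{av}\Theta|\ge1-C\sqrt\delta$.

The degree of $G/|G|$ equals $\int\Theta\,|G|^{-N}dm$, which is nonzero for small $\delta_0$. ∎

*Proof of Theorem 2.* The Lipschitz bound was proved in §5, and the distortion bound is Proposition 7.

For surjectivity, write $\Pi F=TG$ with a constant matrix $T$. By Proposition 6(i) and (iii), $F$ and $TG$ are homotopic as maps into $\mathbb R^N\setminus\{0\}$. Since $G/|G|$ is onto and $TG$ never vanishes, $T$ is invertible. So $\Phi$ has nonzero degree and is onto.

A surjective $(1+C\delta)$-Lipschitz map satisfies $\Phi_\#\operatorname{vol}_M\ge(1+C\delta)^{-n}\operatorname{vol}_{S^n}$. As $\operatorname{vol}M\le\operatorname{vol}S^n$, the total variation bound follows.

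Finally, isometries preserve the kernel $\cos d$ and act orthogonally on the range of $\Pi$. This gives the equivariance. ∎

## 8. The converse inequalities and the proof of Theorem 1

**Lemma 10.** $\lambda_{n+1}-n\le C(\pi-\operatorname{rad}M)$.

*Proof.* We use the disjoint-balls argument of [CMM, §5]. Let $\varepsilon=\pi-\operatorname{rad}M$. Let $V(r)$ be the normalized volume of an $r$-ball in $S^n$, extended by $0$ for $r\le0$ and by $1$ for $r\ge\pi$.

Given $x$, choose $x'$ with $d(x,x')\ge\pi-\varepsilon$. The balls $B_r(x)$ and $B_{\pi-\varepsilon-r}(x')$ are disjoint, so Bishop–Gromov gives
$$\frac{m(B_r(x))}{m(M)}\le1-V(\pi-\varepsilon-r)=V(r+\varepsilon)\le V(r)+C\varepsilon.$$
Since $\int_0^\pi V(r)\sin r\,dr=1$, we obtain
$$\frac{\kappa(x)}{m(M)}=-1+\int_0^\pi\frac{m(B_r(x))}{m(M)}\sin r\,dr\le C\varepsilon.$$
Now apply Lemma 8. ∎

**Lemma 11.** $\delta\le C(\lambda_n-n)$.

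*Proof.* Let $\varepsilon=\lambda_n-n$, which is at most $C\delta$ by Lemma 8. By Lemma 4, for a suitable $C_1(n)$ the map
$$f=(1+C_1\varepsilon)^{-1/2}(G_1,\dots,G_n):M\to\mathbb R^n$$
satisfies
$$\big(\langle\nabla f_i,\nabla f_j\rangle\big)_{ij}=I-ff^T-S',\qquad S'\ge0,\qquad \operatorname{av}\operatorname{tr}S'\le C\varepsilon.$$
Put $u=1-|f|^2\in[0,1]$. Then $|\det df|^2\le\det(I-ff^T)=u$.

*Moments of $u$.* Direct computation gives
$$|\nabla u|^2=4u(1-u)+O(\operatorname{tr}S'),\qquad \Delta u=2-2Nu+O(\varepsilon+\operatorname{tr}S').$$
From $\int\Delta(u^j)=0$ we get, for $1\le j\le N$,
$$(N+2j-2)\operatorname{av}u^j=(2j-1)\operatorname{av}u^{j-1}+O(\varepsilon).$$
The squared coordinate $z_N^2$ on $S^n$ satisfies the same recursion with no error. Hence
$$\operatorname{av}u^N=\alpha+O(\varepsilon),$$
where $\alpha=\alpha(n)>0$ is the average of $z_N^{2N}$ over $S^n$.

*The image of $f$.* Let $z\in\mathbb R^n$ with $|z|<\min|G|$. The map $G-(z,0)$ is homotopic to $G$ in $\mathbb R^N\setminus\{0\}$. By Lemma 9, it takes a value on the last coordinate axis. So $f(M)$ contains the ball $\{|z|<1-\eta\}$, where $\eta=C\delta^{1/N}$.

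A map from a closed $n$-manifold to $\mathbb R^n$ has degree zero. Each regular value in this ball therefore has at least two preimages.

*Conclusion.* By the area formula,
$$(1-\delta)(\alpha+C\varepsilon)\ge\int u^{N-\frac12}|\det df|\,dm\ge\frac2{\operatorname{vol}S^n}\int_{|z|<1-\eta}(1-|z|^2)^{N-\frac12}dz\ge\alpha-C\eta^{N+\frac12}.$$
Thus $\delta\le C\varepsilon+C\delta^{1+\frac1{2N}}$. The last term is absorbed when $\delta_0$ is small. ∎

*Proof of Theorem 1.* The radii of two compact metric spaces differ by at most twice their Gromov–Hausdorff distance. For $\delta\le\delta_0$, Lemma 11, Lemma 10 and Theorem 2 therefore give, with $C$ increasing from step to step,
$$\delta\le C(\lambda_n-n)\le C(\lambda_{n+1}-n)\le C(\pi-\operatorname{rad}M)\le C\,d_{GH}(M,S^n)\le C\delta.$$
In this range, $\lambda_i-n$ is comparable to $1-n/\lambda_i$ for $i=n,n+1$.

For $\delta>\delta_0$ we use the qualitative theorems of Colding [C1, C2] and Aubry [A]. They provide $\varepsilon_0(n)>0$ such that either of the inequalities $\pi-\operatorname{rad}M<\varepsilon_0$ and $\lambda_n-n<\varepsilon_0$ implies $\delta\le\delta_0$. So when $\delta>\delta_0$, all five numbers lie in an interval $[c(n),\pi]$, and they are again comparable. ∎

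## References

[A] E. Aubry, *Pincement sur le spectre et le volume en courbure de Ricci positive*, Ann. Sci. École Norm. Sup. (4) 38 (2005), 387–405.

[CMM] F. Cavalletti, F. Maggi, A. Mondino, *Quantitative isoperimetry à la Levy-Gromov*, Comm. Pure Appl. Math. 72 (2019), 1631–1677.

[C1] T. H. Colding, *Shape of manifolds with positive Ricci curvature*, Invent. Math. 124 (1996), 175–191.

[C2] T. H. Colding, *Large manifolds with positive Ricci curvature*, Invent. Math. 124 (1996), 193–214.

[KP] J. Kim, J. Park, *Rigidity and volume pinching for the sharp gradient estimate in positive Ricci curvature*, arXiv:2609.03739.

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986), 153–201.

[P] P. Petersen, *On eigenvalue pinching in positive Ricci curvature*, Invent. Math. 138 (1999), 1–21; erratum, 155 (2004), 223.

[WZ] B. Wang, X. Zhao, *Canonical diffeomorphisms of manifolds near spheres*, arXiv:2109.14803.
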